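\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BA}{\mathbb A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the homotopy groups of $\Hom(\BZ^k,\Diff^\infty_+(\BS^1))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

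\begin{abstract}
Let $G$ be the group of smooth orientation preserving diffeomorphisms of the circle. We show that the space $\Hom(\BZ^k,G)$ has the weak homotopy type of the torus of $k$-tuples of rotations. Thus it is path-connected, its fundamental group is $\pi_1(G)^k$, and its higher homotopy groups vanish. We also show that it is locally $d$-connected for every $d$. The case $d=0$ answers a question of Rosenberg.
\end{abstract}
\maketitle

\section{Introduction}

For a topological group $G$, the commuting $k$-tuples form a subspace $\Hom(\BZ^k,G)$ of $G^k$. When $G$ is a compact Lie group, G\'omez, Pettet and Souto \cite{GPS} proved that its fundamental group at the trivial representation is $\pi_1(G)^k$. When $G$ is reductive, Pettet and Souto \cite{PS} proved that it deformation retracts to the space of commuting tuples in a maximal compact subgroup. Here we take $G=\Diff^\infty_+(\BS^1)$, with the $C^\infty$ topology. The rotation group $\SO(2)$ is a maximal compact subgroup of $G$, and our main result reads:

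\begin{sat}\label{main}
For every $k\ge1$ the inclusion
$$\SO(2)^k=\Hom(\BZ^k,\SO(2))\hookrightarrow\Hom(\BZ^k,G)$$
is a weak homotopy equivalence. In particular, $\Hom(\BZ^k,G)$ is path-connected and aspherical, and $\pi_1(\Hom(\BZ^k,G))\cong\pi_1(G)^k$.
\end{sat}

The proof also controls the local topology.

\begin{sat}\label{local}
Let $d\ge0$. Every neighborhood $U$ of a point of $\Hom(\BZ^k,G)$ contains a neighborhood $V$ of that point such that all maps $\BS^d\to V$ are null-homotopic in $U$.
\end{sat}

In the 1970s Rosenberg asked whether $\Hom(\BZ^2,G)$ is locally path-connected, a question which motivated part of Yoccoz's work \cite{Yo2}; see \cite{BE,EN} for the history. Theorem \ref{local} gives a positive answer. As far as we know, even the connectedness of this space was open. For actions by homeomorphisms, Eynard-Bontemps and Navas \cite{EN} observed that an averaging argument of Herman makes the inclusion of the rotations a homotopy equivalence, and they raised the question of what happens in higher regularity. Path-connectedness is due to Navas \cite{Na} in class $C^1$, and to Eynard-Bontemps and Navas \cite{EN} in class $C^{1+ac}$. In class $C^\infty$, Bonatti and Eynard-Bontemps \cite{BE} proved that the actions on the interval form a connected space, and so do the actions on the circle in which no pair of generators acts freely. Free actions are smoothly conjugate to rotations under a Diophantine condition, by Fayad and Khanin \cite{FK}. For certain Liouville rotation numbers they are limits of such conjugates, by Benhenda \cite{Ben}.

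Let us describe the argument. Two kinds of actions are easy to deform: those which lie in a smooth flow and those which are generated by a single diffeomorphism. We call an action \emph{tame} if it is assembled from these two kinds. This is a quantitative version of the clean actions of \cite{BE}. We first show that families of tame actions can be contracted. We then show that every action can be approximated, to any precision $\eta$, by a tame action of complexity $\eta^{-o(1)}$, and that a tame family of such complexity and of diameter $\eta$ bounds a tame cone of diameter about $\eta^{1/9}$. The point is that both statements hold at all small scales $\eta$, uniformly on compact sets and with no arithmetic condition. This allows us to join the approximations of a given family at all scales into a single homotopy.

Theorem \ref{main} extends to nilpotent groups, just as Bergeron \cite{Ber} extended the theorem of Pettet and Souto:

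\begin{kor}\label{nilpotent}
If $\pi$ is a finitely generated nilpotent group, then the inclusion of $\Hom(\pi,\SO(2))$ into $\Hom(\pi,G)$ is a weak homotopy equivalence.
\end{kor}

Tame families are treated in section \ref{sec-tame}. Section \ref{sec-est} contains the estimates, and section \ref{sec-general} the proofs of the two theorems. Section \ref{sec-remarks} collects some consequences.

\medskip
\noindent{\bf Remark:} The universal cover of $G$ is a convex set of functions, so both theorems are clear for $k=1$. We suppose throughout that $k\ge2$.

\section{The tame case}\label{sec-tame}

In this section we define tame families and show that they are null-homotopic.

\medskip

Let $\CD$ be the group of smooth increasing diffeomorphisms of $\BR$ which commute with $T(x)=x+1$. Let $\Lambda=\BZ^{k+1}$, with basis $e_0,\dots,e_k$ and word length $|\cdot|$, and put
$$\CX=\{\rho\in\Hom(\Lambda,\CD)\mid\rho(e_0)=T\}.$$
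Lifts of commuting circle diffeomorphisms commute, so $\CX$ is a $\BZ^k$-cover of $\Hom(\BZ^k,G)$. The preimage of $\SO(2)^k$ is the space $\BR^k$ of actions by translations. Hence Theorem \ref{main} says that $\CX$ is weakly contractible.

We write $\|\cdot\|_r$ for the $C^r$ norm and $\exp\xi$ for the time-one map of a vector field $\xi$. For basic facts on translation numbers we refer to \cite{He,Nb}. The translation numbers of $\rho\in\CX$ form a point $\tau$ of the affine space
$$\BA=\{\tau\in\Hom(\Lambda,\BR)\mid\tau(e_0)=1\},$$
which depends continuously on $\rho$. If $\tau(\gamma)>0$ then $\rho(\gamma)>\id$, and the kernel of $\tau$ has a common fixed point. For a rational point $p\in\BA$ we write $p(e_i)=l_i/q_i$ in lowest terms and set
$$\Lambda_p=\ker p,\qquad\varphi_i=q_ie_i-l_ie_0\in\Lambda_p\quad(1\le i\le k).$$
We give $\Hom(\Lambda_p,\BR)$ the norm $|a|=\max_i|a(\varphi_i)|$.

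Suppose that a finitely generated abelian group $\Gamma$ acts through $\CD$. A \emph{moving interval} is a component $J$ of the set of points which are not fixed by all of $\Gamma$. Some element has no fixed point in $J$. Translation numbers relative to it give a non-zero homomorphism $a:\Gamma\to\BR$, unique up to a positive factor, such that
\begin{equation}\label{order}
a(\gamma)>0\quad\Longrightarrow\quad\gamma(x)>x\ \text{ for all }x\in J.
\end{equation}
We call the line $\BR a$, or any of its generators, the \emph{direction} of $J$. By \eqref{order}, the direction at a moved point depends continuously on the action.

A point is \emph{flat} if all elements of $\Gamma$ are infinitely tangent to the identity there. A \emph{block} is a component of the set of points which are not flat. The direction is constant on each block. Indeed, a fixed point which is not flat is isolated among the fixed points. The logarithm of the multiplier there, or else the first Taylor coefficient of $\gamma-\id$ which does not vanish on all of $\Gamma$, is a non-zero homomorphism, and by \eqref{order} it is proportional to $a$ on both sides.

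The action on a block is \emph{cyclic} if it has the form $\gamma\mapsto h^{v(\gamma)}$ for a surjection $v:\Gamma\to\BZ$. It is a \emph{flow with generator} $X=a\otimes\xi$ if it has the form $\gamma\mapsto\exp(a(\gamma)\xi)$, where $\xi$ is smooth on $\BR$ and vanishes outside the block. By Kopell's lemma \cite{Ko} (see also \cite{BE}), a smooth diffeomorphism of a compact interval without interior fixed points is the time-one map of at most one $C^1$ vector field. So the generator is unique as soon as $\Gamma$ has a fixed point.

A \emph{resonance} is a primitive subgroup $N\subset\Lambda$ of rank $k-1$ with $e_0\notin N$. It has \emph{height at most $M$} if it contains $k-1$ independent elements of length at most $M$. The points of $\BA$ which vanish on $N$ form a line $L_N$. Let $\CL_M$ be the union of the finitely many lines of height at most $M$, and let $\CP_M$ be the finite set of points lying on at least two of them. These points are rational.

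\begin{defi}
A \emph{tame family} of height $M$ over a compact metric space $S$ consists of a continuous map $s\mapsto\rho_s\in\CX$ and of positive $1$-periodic vector fields $\xi_s$, defined and continuous on $\{s\mid\tau_s\notin\CL_M\}$, with the following properties.
\begin{enumerate}
\item If $\tau_s\notin\CL_M$, then $\rho_s(\gamma)=\exp(\tau_s(\gamma)\xi_s)$ for all $\gamma\in\Lambda$.
\item If $\tau_s\in L_N\setminus\CP_M$, with $N$ of height at most $M$, then $N$ acts trivially.
\item If $\tau_s=p\in\CP_M$, then on each block of $\Lambda_p$ either a resonance $N\subset\Lambda_p$ of height at most $M$ acts trivially, or else $\Lambda_p$ acts as a flow with generator $a\otimes\xi$, where $|a|=1$.
\item For each $r$, the numbers $\dist(\tau_s,\CP_M)\|\xi_s\|_r$ from (1) and $\|\xi\|_r$ from (3) are bounded.
\end{enumerate}
The \emph{complexity} $c_r$ is the supremum of $M$ and the numbers in (4).
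\end{defi}

A tame family stays tame if $M$ is increased, and the numbers in (4) do not grow. We increase heights whenever we extend or glue families.

\medskip

Near a rational point $p$ it is convenient to change the deck transformation; see \cite{Pe} for a related renormalization. Suppose that $g>\id$ is a diffeomorphism of $\BR$, and that $\omega\ge0$ is a smooth compactly supported function of integral $1$ which is positive on $[0,g(0)]$. Then
\begin{equation}\label{straighten}
H(x)=\int_0^x\sum_{j\in\BZ}\omega(g^jy)\,Dg^j(y)\,dy
\end{equation}
is a diffeomorphism with $HgH^{-1}=T$.

Put $\Gamma=\Lambda_p$ and write $p(\Lambda)=\frac1q\BZ$. Choose $u_j\in\Lambda$ with $p(u_j)=j/q$, $u_0=0$ and $u_{j+q}=u_j+e_0$, and with $i$-th coordinate in $[0,q_i)$ for $1\le i\le k$. Then $\Lambda=\Gamma\oplus\BZ u_1$. If $\tau$ is near $p$, we apply \eqref{straighten} to $g=\rho(u_1)$ and call $\sigma=H\rho H^{-1}$ the \emph{renormalization} of $\rho$. Since $\sigma(u_1)=T$, it amounts to a homomorphism $\Gamma\to\CD$.

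To go back, let $\nu=(\nu_j)$ be a $q$-periodic sequence of smooth functions which are positive on $(-4,4)$ and zero elsewhere, with $\sum_{j=1}^q\int\nu_j=1$. Such sequences form a convex set. Let $\sigma:\Lambda\to\CD$ be any action such that $\sigma(u_1)=T$ and all $\sigma(u_{j+1}-u_j)$ have translation number in $[\frac12,\frac32]$. The intervals $\sigma(u_j)[0,3]$ cover $\BR$, and $\sigma(u_i)[-4,4]$ meets $\sigma(u_j)[-4,4]$ only if $|i-j|\le18$. Define a diffeomorphism $\Psi$ by
\begin{equation}\label{rec}
\Psi(0)=0,\qquad d\Psi=\sum_{j\in\BZ}\sigma(u_j)_*(\nu_j\,dy).
\end{equation}
Then $\Psi\sigma\Psi^{-1}$ lies in $\CX$. We call it the \emph{reconstruction} of $(\sigma,\nu)$. Fix a smooth function $\beta$ which is positive on $(-4,4)$ and zero elsewhere. If $\sigma$ is the renormalization of $\rho$ and
\begin{equation}\label{nu}
\nu_j=\frac{\beta}{\sum_i\beta\circ\sigma(u_j-u_i)}\;D(\rho(u_j)\circ H^{-1}),
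\end{equation}
then $\Psi=H^{-1}$, so that the reconstruction is $\rho$. These constructions are all continuous.

Let $\CV$ be a finite set of rational directions for $\Gamma$. A compact family $\sigma_s:\Gamma\to\CD$ is \emph{$\CV$-tame} if
\begin{itemize}
\item the action is cyclic on the blocks with direction in $\CV$, and is a flow on all other blocks;
\item the generators of these flows are $T$-equivariant and uniformly bounded in each $C^r$;
\item they depend continuously on $s$ among the members without fixed points.
\end{itemize}
Suppose that $p\in\CP_M$ and that the $\tau_s$ lie in a ball about $p$ which meets only those lines of $\CL_M$ that contain $p$. Then the renormalization of a tame family is $\CV$-tame, where $\CV$ consists of the directions whose kernel has height at most $M$. Conversely, a reconstruction of a $\CV$-tame family is tame for every $M$ such that $p\in\CP_M$ and the kernels of the elements of $\CV$ have height at most $M$. For this note that an action which is trivial on a resonance, or which preserves a positive vector field, automatically satisfies (2) and (3).

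\medskip

We now describe how to cut off a $\CV$-tame family. Fix a primitive integral generator $v$ of each element of $\CV$. Let $\eps>0$ be much smaller than the distances between these directions. Choose a continuous self-map $\Phi$ of $\Hom(\Gamma,\BR)$ which commutes with scalars, moves each $a$ by $O(\eps|a|)$, and retracts the closed $\eps$-cone about each $\BR v\in\CV$ onto $\BR v$. Put $w(a)=\min(1,\dist(\BR a,\CV)/\eps)$. Finally, let $\chi:\BR/\BZ\to[0,1]$ be smooth. We deform the action on each block in two stages, both parametrized by $t\in[0,1]$.

In the first stage cyclic blocks are left alone, and a generator $a\otimes\xi$ is replaced by $((1-t)a+t\Phi(a))\otimes\xi$.

In the second stage let $\chi_t=1-t+t\chi$, and let $w$ be the weight of the original direction. If $w=1$ we use the flow with generator $\Phi(a)\otimes\chi_t\xi$. If $w<1$, the first stage has produced a cyclic action $h^{v(\gamma)}$; when $w>0$ we scale $a$ and $\xi$ so that $\Phi(a)=v$ and $h=\exp\xi$. We replace $h$ by
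$$h_t=w\exp(\chi_t\xi)+(1-w)\bigl(\id+\chi_t\cdot(h-\id)\bigr).$$

\begin{lem}\label{cut}
Suppose that the maps $\id+\chi\cdot(h-\id)$ have derivative uniformly bounded below by a positive constant, as is the case if $\chi$ is constant. Then the two stages define a $\CV$-tame family over $S\times[0,2]$.
\end{lem}

\begin{proof}
On each block the new maps are uniformly bounded in every $C^r$, and they are infinitely tangent to the identity at its ends. So they are smooth on $\BR$, and it suffices to prove pointwise continuity. Let $s_n\to s$ and $x\in\BR$.

If $\sigma_s$ fixes $x$, then the displacement of $x$ under $\sigma_{s_n}$ tends to zero. By the uniform Lipschitz bounds, the generators at $x$ tend to zero too, and so does the displacement of $x$ during the deformation.

Suppose that $x$ lies in a moving interval $J$ of $\sigma_s$. The directions of $\sigma_{s_n}$ at $x$ converge to that of $J$. If the limit is not in $\CV$, then the generators converge on $J$ to the generator of $\sigma_s$. This holds by assumption if $J=\BR$, and by compactness and uniqueness otherwise. Our formulas are continuous in the generator, so we are done. If the limit is in $\CV$, then the effect of the first stage tends to zero, and so does $w$. Hence the maps $h_t$ converge on $J$ to $\id+\chi_t\cdot(h-\id)$, as required.

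The same argument shows that the new generators are continuous wherever the new direction is not in $\CV$.
\end{proof}

For a resonance $N$, let $\CC_N\subset\CX$ be the set of actions which are trivial on $N$. Choose a basis $u,u'$ of $\Lambda/N$ with $e_0=mu$ and $m\ge1$. For $\rho\in\CC_N$ put
\begin{equation}\label{cyclic}
H=\frac1m\sum_{j=0}^{m-1}\Bigl(\rho(ju)-\frac jm\Bigr),\qquad g=H\rho(u')H^{-1}.
\end{equation}
Then $H$ conjugates $\rho(u)$ to $x\mapsto x+1/m$, and $g$ commutes with this translation. Conversely, every pair $(H,g)\in\CD^2$ with $g$ commuting with $x\mapsto x+1/m$ defines an element of $\CC_N$. Thus $\CC_N$ is a retract of a convex set. By Dugundji's theorem \cite{Du}, every continuous map from a closed subset of a metric space to $\CC_N$ extends to the whole space.

\begin{sat}\label{tamecase}
Every tame family is null-homotopic in $\CX$.
\end{sat}

\begin{proof}
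Choose small disjoint closed balls about the points $p\in\CP_M$. Renormalize the members with $\tau_s$ in such a ball, apply Lemma \ref{cut} with $\chi=0$, and reconstruct using \eqref{nu}. This is possible because the deformation increases translation numbers on $\Lambda_p$ by at most a bounded factor. At time $2$ the group $\Lambda_p$ acts trivially. We run the deformation for a time which depends continuously on $\tau_s$, is $0$ on the boundary of the ball, and is $2$ on the ball of half the radius. Call the resulting family $\rho'_s$.

Outside the smaller balls the fields $\xi_s$ are bounded in every $C^r$. They are also bounded below, because $\int_0^1dx/\xi_s=1$. In the renormalized coordinate they remain invariant during the deformation, unless the action becomes cyclic. So there is a compact set $\CK\subset\CD$ such that each $\rho'_s$ either lies in one of finitely many sets $\CC_N$ or is conjugated to translations by an element of $\CK$. Let $S_N$ and $S_0$ be the corresponding closed subsets of $S$. An action which is trivial on two different resonances is finite modulo $T$, and is linearized by averaging. After enlarging $\CK$ we may thus assume that the sets $S_N$ meet each other only inside $S_0$.

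For $s\in S_0$ and $m\ge1$ form Herman's average
$$H_{s,m}=m^{-k}\sum_\gamma\bigl(\rho'_s(\gamma)-\tau'_s(\gamma)\bigr),$$
taken over all $\gamma=\sum_{i\ge1}\gamma_ie_i$ with $0\le\gamma_i<m$, and interpolate linearly between integer values of $m$. These maps stay in a compact subset of $\CD$, and
$$H_{s,m}\circ\rho'_s(e_i)=H_{s,m}+\tau'_s(e_i)+O(1/m)$$
in every $C^r$. Therefore the actions $\gamma\mapsto H_{s,m}^{-1}\circ(H_{s,m}+\tau'_s(\gamma))$ define a homotopy $S_0\times[1,\infty]\to\CX$ from the translations by $\tau'_s$ to $\rho'_s$. Over $S_0\cap S_N$ it takes values in $\CC_N$. It therefore extends to a map $S_N\times[1,\infty]\to\CC_N$ with the same description at both ends. These maps fit together and deform $\rho'$ into the contractible space of translations.
\end{proof}

\section{Distortion estimates}\label{sec-est}

In this section we prove the estimates which are needed to compare an arbitrary action with a tame one.

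\medskip

From now on all objects depend on an index $n$, which we suppress, and $\eta=\eta_n>0$ tends to zero. Statements are meant for large $n$, and uniformly in all other variables. We write $x\lesssim y$ if $x\le Cy$ with $C$ independent of $n$, and $x\asymp y$ if $x\lesssim y\lesssim x$.
\begin{itemize}
\item A number is \emph{moderate} if its absolute value is at most $\eta^{-\theta}$ for every $\theta>0$, and \emph{small} if it is at most $\eta^\theta$ for some $\theta>0$.
\item A function is $O^*(\delta)$ if each of its $C^r$ norms is at most $\delta$ times a moderate number. It is moderate if it is $O^*(1)$. For a diffeomorphism $g$ we also ask that $1/Dg$ be moderate.
\item An action, or a family of actions, is \emph{bounded} if $|\tau(e_i)|\lesssim1$ and $\|\log D\rho(e_i)\|_r\lesssim1$ for all $i$ and $r$.
\end{itemize}
Distances between actions are measured on the generators. On an interval of length at least $\ell$, where $\ell\le1$, we have the interpolation inequality
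\begin{equation}\label{interp}
\|\psi\|_r\le C_R\,\ell^{-r}\|\psi\|_0^{1-r/R}\|\psi\|_R^{r/R}\qquad(r\le R).
\end{equation}
Suppose that $1/\ell$ is moderate, that $\|\psi\|_0\le\delta$ with $\delta\ge\eta^A$ for a constant $A$, and that $K^{-R}\|\psi\|_R$ is moderate for every $R$. Taking $R$ large, we see that $\|\psi\|_r$ is at most $\delta K^r$ times a moderate number. In particular, for $K=1$ we get $\psi=O^*(\delta)$.

The first part of the following lemma is a classical estimate of Herman and Yoccoz \cite{He,Yo1}.

\begin{lem}\label{words}
Let $G_j=g_j\circ\dots\circ g_1$ for $0\le j\le m$.
\begin{enumerate}
\item[(a)] If $|D^i\log Dg_j|\le E^i$ for all $j$ and $1\le i\le r$, then
$$|D^r\log DG_m(x)|\le C_r\Bigl(E\sum_{j<m}DG_j(x)\Bigr)^r.$$
\item[(b)] Suppose that $g_j,g'_j\in\CD$ are moderate and $g'_j-g_j=O^*(\delta)$. Suppose also that $m\le B$ and that $DG_j(x)^{\pm1}\le B$ for all $j$, at some point $x$. If $\delta B^{C_1}$ is small, then the $r$-jets at $x$ of $G_m$ and $g'_m\circ\dots\circ g'_1$ differ by $O^*(\delta B^{C_r})$.
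\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma=E\sum_{j<m}DG_j(x)$. By induction on $r$, we have $|D^iG_j|\le C\,DG_j\,\Sigma^{i-1}$ at $x$ for $1\le i\le r$. The chain rule then bounds the $r$-th derivative of $\log Dg_{j+1}\circ G_j$ by $CE\,DG_j\,\Sigma^{r-1}$. Summing over $j$ gives (a).

For (b), let $G^t_j$ be the products of the maps $(1-t)g_j+tg'_j$. Then
$$\partial_tG^t_i=\sum_{j\le i}\bigl(D(G^t_i\circ(G^t_j)^{-1})\circ G^t_j\bigr)\cdot\bigl((g'_j-g_j)\circ G^t_{j-1}\bigr).$$
As long as all $DG^t_j(x)^{\pm1}$ are at most $2B$, part (a) shows that the $r$-jet of this sum at $x$ is $O^*(\delta B^{C_r})$. The case $r=1$ shows that this condition persists up to $t=1$.
\end{proof}

\begin{lem}\label{elementary}
\begin{enumerate}
\item[(a)] Suppose that $\psi>0$ and $|D^2\psi|\le B$ on the interval of radius $\sqrt{\psi(x)/B}$ about $x$. Then an orbit of $\id\pm\psi$, or of the flow of $\psi$, needs time at least $1/(3\sqrt{B\psi(x)})$ to cross this interval.
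\item[(b)] We have $|\exp(t\xi)(x)-x|\gtrsim|\xi(x)|\min(|t|,1/\|D\xi\|_0)$.
\item[(c)] If $\xi$ is periodic and both $\xi$ and $\exp\xi$ are moderate, then $D\exp(t\xi)$ is moderate for $|t|\le1$. If moreover $\xi'=\xi+O^*(\delta)$ is periodic and $\delta$ is small, then $\exp\xi'=\exp\xi+O^*(\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), positivity at the two ends gives $|D\psi(x)|\le\frac32\sqrt{B\psi(x)}$, so that $\psi\le3\psi(x)$ on the interval. Part (b) holds because $\log|\xi|$ has derivative $D\xi$ along trajectories.

For (c), let $B$ be a moderate bound for $\|\xi\|_2$ and $D\exp(\pm\xi)$. At the zeros of $\xi$ we have $|D\xi|\le\log B$. If $|\xi(x)|\le1/B$ and $|D\xi(x)|\ge2$, there is a zero within $1/B$ of $x$. So $|D\xi|\le2+\log B$ wherever $|\xi|\le1/B$. Hence $\log|\xi|$ changes by at most $2+3\log B$ in unit time. This bounds $D\exp(t\xi)=(\xi\circ\exp(t\xi))/\xi$. Now apply Lemma \ref{words} to $m$ copies of $\exp(t\xi/m)$, for a moderate $m\ge B$.
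\end{proof}

Fix a bounded action $\rho$ and a generator $f=\rho(e_i)$. A \emph{scale} consists of data $(\varphi,Q,J,a)$ of one of the following two types.
\begin{enumerate}
\item Let $l/q\ne\tau(e_i)$ be a convergent of the continued fraction of $\tau(e_i)$, and let $Q$ be the next denominator. Put $\varphi=\pm(qe_i-le_0)$, with the sign for which $\tau(\varphi)>0$; then $1/(2Q)\le\tau(\varphi)\le1/Q$. Put $J=\BR$ and $a=\tau/\tau(\varphi)$.
\item Let $\tau=p$ be rational, and let $J$ be a moving interval of $\Lambda_p$. Let $a:\Lambda_p\to\BR$ be as in \eqref{order}, and let $\varphi=\pm\varphi_i$ satisfy $a(\varphi)=1$. Put $Q=\infty$; in formulas this stands for an arbitrarily large integer.
\end{enumerate}
Let $F=\rho(\varphi)$. A \emph{window} is an interval $W_x=[F^{-m}x,F^mx]$, where $x\in\rho(\Lambda)J$ and $m\ge3$ is any constant. We \emph{rescale} it by the affine map which sends $[x,Fx]$ to $[0,1]$. The next lemma controls long words in all the generators by averaging over the orbit of one of them. For a related use of averaging see \cite{DKN}.

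\begin{lem}\label{windows}
\begin{enumerate}
\item[(a)] We have $DF\asymp1$ on $J$. For $|j|\le Q$, the rescaled maps $f^j:W_x\to W_{f^jx}$ are bounded in every $C^r$.
\item[(b)] If $|\gamma|\lesssim Q$ and $|a(\gamma)|\lesssim1$, then $D\rho(\gamma)\asymp1$ on $J$, and $\rho(\gamma)$ is bounded in every $C^r$ on rescaled windows. Moreover, for each $x$ there is $0\le j<Q$ such that, on the rescaled window $W_{f^jx}$,
$$|D^{r+1}\rho(\gamma)|\lesssim(|\gamma|/Q)^r\qquad\text{for all }r\ge1.$$
\end{enumerate}
\end{lem}

\begin{proof}
We claim that the intervals $f^j(W_x)$, $0\le j<Q$, overlap on the circle with bounded multiplicity. Suppose that $\lambda=je_i+le_0$ takes $W_x$ to an interval which meets $W_x$. In type (1) this forces $|a(\lambda)|\le2m$, while by the best approximation property the values $a(\lambda)$ with $0\le j<Q$ are $1$-separated. In type (2), $\lambda$ preserves a bounded moving interval. So $\tau(\lambda)=0$, and $\lambda$ is a multiple of $\varphi$ with $|a(\lambda)|\le2m$. This proves the claim.

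It follows that $\sum_{j<Q}|f^j(W_x)|\lesssim1$. Hence $\log Df^j$ has bounded oscillation on each window for $|j|\le Q$. This applies to $F$, and it gives
$$DF(f^jx)=DF(x)\,Df^j(Fx)/Df^j(x)\asymp DF(x).$$
In type (1) the gaps between the above values $a(\lambda)$ are at most $2$, so the windows $f^j(W_x)$ cover the circle. In type (2) the windows $F^j(W_x)$ cover $J$. In both cases $DF$ takes the value $1$, and so $DF\asymp1$. Therefore $F-\id$ varies by a bounded factor on each window. Lemma \ref{words}(a) completes the proof of (a).

Write $\rho(\gamma)$ as a word in the generators, with partial products $G_l$. Each $G_l(W_x)$ is a window, so
$$\sum_{j<Q}\ \sum_{l<|\gamma|}|G_lf^j(W_x)|=\sum_{l<|\gamma|}\ \sum_{j<Q}|f^jG_l(W_x)|\lesssim|\gamma|.$$
Thus $\sum_l|G_l(W')|\lesssim|\gamma|/Q$ for some $W'=f^j(W_x)$. On $W'$ all $\log DG_l$ have bounded oscillation, and $\sum_lDG_l\lesssim|\gamma|/(Q|W'|)$. The window $\rho(\gamma)W'$ lies a bounded number of fundamental domains of $F$ away from $W'$, so $D\rho(\gamma)\asymp1$ on $W'$. Lemma \ref{words}(a) now gives the last assertion. The others follow from (a), because $\rho(\gamma)=f^{-j}\rho(\gamma)f^j$.
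\end{proof}

\begin{lem}\label{poly}
For a scale of type (1) we have $F-\id\gtrsim Q^{-C}$, and $D\rho(\gamma)^{\pm1}\lesssim Q^C$ whenever $|\gamma|\le Q$. Here $C$ depends only on the bounds for $\rho$.
\end{lem}

\begin{proof}
Let $F'=\rho(\varphi')$ belong to the next scale of the same generator. By Lemma \ref{windows} it is bounded in $C^2$ on the rescaled windows of $F$. It has no fixed point and crosses a window in $\lesssim1/a(\varphi')$ steps. Lemma \ref{elementary}(a) gives
$$F'-\id\ \ge\ c\,\bigl(\tau(\varphi')/\tau(\varphi)\bigr)^2\,(F-\id),$$
with a uniform $c>0$. For the first scale it gives $F-\id\ge c\,\tau(\varphi)^2$. Since $O(\log Q)$ scales precede a given one, the first claim follows. Hence, for $0\le j<Q$,
$$Df^j(x)\asymp\frac{(F-\id)(f^jx)}{(F-\id)(x)}$$
satisfies the second claim. Finally, any $\gamma$ with $|\gamma|\le Q$ can be written as $\gamma'+je_i+le_0$ with $0\le j<Q$, $|a(\gamma')|\le2$ and $|\gamma'|\lesssim Q$. Lemma \ref{windows}(b) applies to $\gamma'$.
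\end{proof}

An element with tiny translation number could conceivably move some points much further than others. This does not happen for words which are short compared with $Q$.

\begin{lem}\label{compare}
Let $A>0$ be a constant. Suppose that $|\gamma|/Q$ is small and that $\eps=|a(\gamma)|\le1$. Then $g=\rho(\gamma)$ satisfies $|g-\id|\lesssim(\eps+\eta^A)(F-\id)$ on $J$. If $\eps\ge\eta^A$, then $|g-\id|\asymp\eps\,(F-\id)$.
\end{lem}

\begin{proof}
Choose $r$ with $(|\gamma|/Q)^r\le\eta^{2A}$, and use windows with $m=r+2$. By Lemma \ref{windows}(a) we may replace $x$ by the point $f^jx$ of Lemma \ref{windows}(b). On the rescaled window, $\psi=g-\id$ is then within $O(\eta^{2A})$ of a polynomial of degree at most $r$.

Let $\mu=|\psi(y)|$ be the minimum of $|\psi|$ on $[F^{-2}x,F^2x]$. Since $g$ commutes with $F$, we have $|\psi(F^jy)|\lesssim\mu$ for $0\le j\le r$. These $r+1$ points are uniformly separated, so Lagrange interpolation gives
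$$\max|\psi|\lesssim\mu+\eta^{2A}.$$
If $\mu>0$, a power of $g$ with exponent $O(1/\mu)$ takes $x$ beyond $F^2x$. Hence $\mu\lesssim\eps$ by \eqref{order}. If $\eps>0$, a power with exponent $O(1/\eps)$ takes $x$ beyond $Fx$. Hence $\eps\lesssim\max|\psi|$. Both claims follow.
\end{proof}

We can now extract an approximate flow from a single element. Let $g=\rho(\gamma)$ and $\Delta\psi=\psi\circ g-\psi$. For a constant $d$ put
\begin{equation}\label{log}
\xi=\frac1{a(\gamma)}\sum_{j=1}^d\frac{(-1)^{j-1}}j\,\Delta^j(\id).
\end{equation}

\begin{lem}\label{flow}
Suppose that $|\gamma|/Q$ and $\eps=|a(\gamma)|$ are small, and that $\eps\ge\eta^A$.
\begin{enumerate}
\item[(a)] On rescaled windows $\xi$ is positive, and $\xi$ and $1/\xi$ are moderate.
\item[(b)] If $h\in\rho(\Lambda)$ is moderate as a map between rescaled windows, then $Dh\cdot\xi/(\xi\circ h)=1+O^*(\eps^d)$ at each point.
\item[(c)] If $|\lambda|\lesssim Q$ and $|a(\lambda)|\lesssim1$, then $\rho(\lambda)(x)=\exp(a(\lambda)\xi)(x)+O^*(\eps^{d-1})$ at each $x\in J$.
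\end{enumerate}
The same holds if \eqref{log} is formed after a moderate change of coordinate.
\end{lem}

\begin{proof}
We work in rescaled windows. We use Lemmas \ref{windows} and \ref{compare} only up to moderate factors, which accounts for the last sentence. By Lemma \ref{compare} and interpolation, $g-\id=O^*(\eps)$. Hence $\Delta^j(\id)=O^*(\eps^j)$, and $Y=a(\gamma)\xi$ equals $g-\id+O^*(\eps^2)$. This gives (a).

The polynomial $P_x(t)=\sum_{j=0}^d\binom tj\Delta^j(\id)(x)$ takes the value $g^t(x)$ at $t=0,\dots,d$, and $P_x'(0)=Y(x)$. For $j\ge1$ its $j$-th derivative is $O^*(\eps^j)$ on $[0,d]$. So the $(d+1)$-st derivative of $h\circ P_x$ is $O^*(\eps^{d+1})$. Since $h$ commutes with $g$, the interpolation polynomial of $h\circ P_x$ is $P_{h(x)}$. Comparing derivatives at $0$ gives $Dh\cdot Y=Y\circ h+O^*(\eps^{d+1})$, which is (b).

Next, we have $P_{g(x)}(t)-P_x(t+1)=\binom td\Delta^{d+1}(\id)(x)$. Thus the function $P_x'-Y\circ P_x$ is $O^*(\eps^{d+1})$ at $t=0,\dots,d$. Its $(d+1)$-st derivative obeys the same bound, and so the function does on all of $[0,d]$. It follows that
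\begin{equation}\label{timeg}
\int_x^{g(x)}\frac{dy}{\xi(y)}=a(\gamma)\bigl(1+O^*(\eps^d)\bigr).
\end{equation}
Use the time of the flow of $\xi$ as a coordinate on a window. By (b), each of the maps $h=F,g,\rho(\lambda)$ is there within $O^*(\eps^d)$ of a translation, say by $c_h$. By \eqref{order}, the points $h^jF^{-\lfloor ja(h)\rfloor}(x)$ stay in the window for all $j$. Letting $j\to\infty$ we obtain $c_h=a(h)c_F+O^*(\eps^d)$. For $h=g$, this and \eqref{timeg} give $c_F=1+O^*(\eps^{d-1})$. Taking $h=\rho(\lambda)$ proves (c).
\end{proof}

A bounded action is \emph{nearly periodic} if $|\tau-p|$ is small for some rational point $p$ with moderate denominator. It is \emph{aperiodic} if it is not nearly periodic along any subsequence.

\begin{lem}\label{aperiodic}
If $\rho$ is aperiodic, then for every $\theta>0$ there is a scale of type (1) such that $Q\le\eta^{-\theta}$ and $1/Q$ is small. Moreover, $\rho(\gamma)$ is moderate whenever $|\gamma|$ is.
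\end{lem}

\begin{proof}
For each $i$ take the last convergent of $\tau(e_i)$ with denominator at most $\eta^{-\theta}$. It lies within $\eta^\theta$ of $\tau(e_i)$. So the largest of these denominators, $Q$, is not moderate along any subsequence, which means that $1/Q$ is small. As $\theta$ is arbitrary, the second claim follows from Lemmas \ref{poly} and \ref{words}(a).
\end{proof}

In the nearly periodic case we have to control the renormalization. Call $\gamma\in\Lambda$ \emph{short} if $|p(\gamma)|\lesssim1$ and its $i$-th coordinate is $O(q_i)$ for $1\le i\le k$. The group $\Gamma=\Lambda_p$ contains the $\varphi_i$, so it has a short basis $b_1,\dots,b_k$. We use this basis to measure distances between actions of $\Gamma$. Note that $|a(b_j)|\lesssim|a|$.

We always spell an element $\gamma\in\Gamma$ as a word in the $\pm b_j$ which follows the segment $[0,\gamma]$, staying within $1$ of it in each coordinate. If $\gamma$ is short, or satisfies $|a(\gamma)|\lesssim|a|$, then the same is true of all partial sums.

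\begin{lem}\label{renorm}
Let $\rho_s$ be a bounded family of diameter $O^*(\eta)$ with a nearly periodic member. Then all $|\tau_s-p|$ are small, and we can renormalize so that the following hold.
\begin{enumerate}
\item[(a)] The pairs $(\sigma_s,\nu_s)$ are moderate and form a family of diameter $O^*(\eta)$.
\item[(b)] If $\delta$ is small and $(\sigma,\nu)$ is within $O^*(\delta)$ of $(\sigma_s,\nu_s)$, then its reconstruction is within $O^*(\delta)$ of $\rho_s$. Renormalization and reconstruction change the $C^r$ norms of equivariant vector fields by moderate factors.
\item[(c)] There is $c>0$ such that, on a block of $\sigma_s$ with direction $a$, the numbers $D\sigma_s(\gamma)(x)^{\pm1}$ are moderate whenever $|\gamma|\le\eta^{-c}$ and $|a(\gamma)|\lesssim|a|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_0$ be the given member. By Legendre's criterion, $l_i/q_i$ is a convergent of $\tau_0(e_i)$. By Lemmas \ref{poly} and \ref{words}, for short $\gamma$ the map $\rho_0(\gamma)$ is moderate and $\rho_s(\gamma)=\rho_0(\gamma)+O^*(\eta)$. Now $\rho_0(\varphi_i)$ has small displacement at some point, and hence so does $\rho_s(\varphi_i)$. By Lemma \ref{elementary}(a), $\tau_s(\varphi_i)$ is small.

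The same lemma shows that the displacement of $\rho_s(u_1)$ is bounded below by the inverse of a moderate number. So in \eqref{straighten} we can use a single moderate $\omega$ which, for all $s$, is supported in $[\rho_s(-u_1)(0),\rho_s(2u_1)(0)]$ and has moderate inverse on $[0,\rho_s(u_1)(0)]$. On bounded intervals the maps $H_s^{-1}$ are then moderate and within $O^*(\eta)$ of each other. Together with \eqref{nu}, this gives (a).

In (b), Lemma \ref{words}(b) shows that $\sigma(\gamma)=\sigma_s(\gamma)+O^*(\delta)$ for all short $\gamma\in\Gamma$. Let $V_i$ be a primitive of $\nu_i$. By \eqref{rec}, the chart $\Psi_j=\Psi\circ\sigma(u_j)$ is given by
$$\Psi_j=\sum_i\bigl(V_i\circ\sigma(u_j-u_i)-V_i(\sigma(-u_i)(0))\bigr).$$
Let $|j|\lesssim q$ and restrict to a bounded interval. Then only $O(q)$ terms are non-zero. They depend on $\sigma$ only through elements $u_{i'}-u_i$ with $|i'-i|\lesssim1$, and these differ from $(i'-i)u_1$ by short elements of $\Gamma$. So $\Psi_j$ is moderate, and it is within $O^*(\delta)$ of the corresponding chart for $(\sigma_s,\nu_s)$. The reconstruction $\rho$ satisfies
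$$\rho(e_l)\circ\Psi_j=\Psi_{j'}\circ\sigma(e_l+u_j-u_{j'}),\qquad j'=j+q\,p(e_l),$$
and $e_l+u_j-u_{j'}$ is a short element of $\Gamma$. The intervals $\Psi_j[0,3]$ with $0\le j\le q$ cover $[0,1]$, so (b) follows.

For (c), choose $i$ with $|a(\varphi_i)|=|a|$. Then $\pm\varphi_i$ defines a scale on each moving interval of the block. It has type (2) if $\tau_s=p$. Otherwise it has type (1), and $Q\ge1/(2|\tau_s(\varphi_i)|)$. In both cases $1/Q$ is small, and Lemma \ref{windows}(b) applies.
\end{proof}

\section{The general case}\label{sec-general}

In this section we deduce Theorems \ref{main} and \ref{local} from the following two statements. A tame family has \emph{moderate complexity} if each $c_r$ is moderate.

\begin{prop}\label{approx}
Every bounded action is within $O^*(\eta)$ of a tame action of moderate complexity.
\end{prop}

\begin{prop}\label{cone}
Every bounded tame family over $S$ of moderate complexity and diameter $O^*(\eta)$ extends to a tame family over the cone on $S$, of moderate complexity and diameter $O^*(\eta^{1/9})$.
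\end{prop}

We start with a reduction. For each $n$, consider the largest $r\le n$ for which there is a solution with $c_r\le\eta^{-1/r}$ and with $C^r$ error at most $\eta$, respectively $\eta^{1/9}$. We must show that this $r$ tends to infinity. For this we may pass to subsequences, and we may treat one value of $r$ at a time.

Accordingly, we fix a sufficiently small $\theta>0$ and put $K=\eta^{-\theta}$. We write $O^K(\delta)$ for a quantity whose $C^r$ norms are at most $\delta K^{C_r}$, with $C_r$ independent of $\theta$. It is enough to find solutions of complexity $O^K(1)$ and with error $O^K(\eta^2)$, respectively $O^K(\eta^{1/8})$.

Two constructions will be used in the nearly periodic case of both proofs.

\medskip
\noindent\emph{The cutoff.} Let $\sigma_s$ be as in Lemma \ref{renorm}, and fix a member $\sigma_0$. Let $\delta=\eta^{1/2}$; for a family with a single member we also allow $\delta=\eta^4$. Let $E$ be the set of points which some $\sigma_0(b_j)$ moves by at least $\delta$. By Taylor's formula, the maps $\sigma_s(b_j)$ have displacement at most $\eta^5$ within distance $4\ell$ of a flat point of $\sigma_s$, if $\ell$ is any fixed positive power of $\eta$. By a diagonal argument this remains true for some $\ell\le1$ with $1/\ell$ moderate. Then each component $I$ of the open $3\ell$-neighborhood of $E$ lies in a single block of every $\sigma_s$.

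Choose a moderate function $\chi:\BR/\BZ\to[0,1]$ which is $1$ within distance $\ell$ of $E$ and $0$ beyond distance $2\ell$. By \eqref{interp}, all $\sigma_s(b_j)-\id$ are $O^*(\delta)$ within distance $\ell/2$ of the set $\{\chi\ne1\}$.

\medskip
\noindent\emph{The rational approximation.} Let $a$ be a direction, normalized so that $|a|=a(\varphi_i)=1$. For $j\ne i$, Dirichlet's theorem gives
$$\gamma_j=m_j\varphi_j-m'_j\varphi_i\quad\text{with}\quad1\le m_j\le K,\quad|a(\gamma_j)|\le1/K.$$
Let $v:\Gamma\to\BZ$ be a surjection which kills the $\gamma_j$, and choose $\gamma_v$ with $v(\gamma_v)=1$, so that $|v|$ and $|\gamma_v|$ are $O^K(1)$. The projection $\Pi(a')=a'(\varphi_i)\,v/v(\varphi_i)$ satisfies
\begin{equation}\label{project}
|a'-\Pi(a')|\le\max_j|a'(\gamma_j)|\qquad\text{for all }a'\in\Hom(\Gamma,\BR).
\end{equation}

\begin{proof}[Proof of Proposition \ref{approx}]
\emph{Suppose that $\rho$ is aperiodic.} Take a scale as in Lemma \ref{aperiodic}, belonging to the generator $e_i$. For $j\notin\{0,i\}$, Dirichlet's theorem gives a non-zero $\gamma_j\in\BZ e_j+\BZ e_i+\BZ e_0$ with $|\gamma_j|\lesssim Q^{2/3}$ and $|\tau(\gamma_j)|\le Q^{-4/3}$. By the best approximation property, its $e_j$-coordinate is not zero.

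Assume that $|\tau(\gamma_j)|\ge\eta^4$ for some $j$. Then Lemma \ref{flow} applies to $\gamma_j$ and gives a positive periodic field $\xi$. By Lemma \ref{poly}, both $\xi$ and $1/\xi$ are $O^K(1)$, with exponents independent of $d$. Let $H\in\CD$ have derivative proportional to $1/\xi$. By Lemma \ref{flow}(b), each function $H\circ\rho(e_l)-H$ has oscillation $O^*(\eps^d)$, and it takes the value $\tau(e_l)$. Take $d$ large and use \eqref{interp}. We find that the tame action $\gamma\mapsto H^{-1}\circ(H+\tau(\gamma))$ is within $O^K(\eta^2)$ of $\rho$.

Assume instead that $|\tau(\gamma_j)|<\eta^4$ for all $j$. Let $N$ be the resonance containing the $\gamma_j$. It has a basis in the parallelepiped which they span. By Lemma \ref{compare}, the elements of this basis have displacement $\lesssim K\eta^4$. By Lemmas \ref{poly} and \ref{words}(a) and by \eqref{interp}, they act as $\id+O^K(\eta^2)$. Choose a projection $\varpi:\Lambda\to\Lambda$ with kernel $N$ and norm $O^K(1)$. Then $\rho\circ\varpi$ is trivial on $N$ and is within $O^K(\eta^2)$ of $\rho$ on $e_0,\dots,e_k$. Conjugate $\rho(\varpi e_0)$ to $T$ by \eqref{straighten}, using a fixed $\omega$ whose integer translates add up to $1$. The conjugacy is $\id+O^K(\eta^2)$ on bounded intervals. We obtain an element of $\CC_N$ within $O^K(\eta^2)$ of $\rho$.

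\emph{Suppose that $\rho$ is nearly periodic.} By Lemma \ref{renorm}(b) it is enough to approximate its renormalization $\sigma$. Use the cutoff with $\delta=\eta^4$. The new action will be trivial outside the intervals $I$, which we treat one at a time modulo $T$. Apply the rational approximation to the direction $a$ of the block containing $I$. On the moving intervals of this block we use the scales from the proof of Lemma \ref{renorm}(c). As $\theta$ is small, $|\gamma|/Q$ is small for all the words $\gamma$ below.

Assume that $|a(\gamma_j)|<\eta^4$ for all $j$, and let $h=\sigma(\gamma_v)$. Then $\sigma(b_l)=h^{v(b_l)}\sigma(\lambda)$, where $\lambda\in\ker v$ has length $O^K(1)$. By \eqref{project} we have $a(\lambda)=O^K(\eta^4)$. On the block, $\sigma(\lambda)-\id$ is $O^K(1)$ by Lemmas \ref{renorm}(c) and \ref{words}(a). It is therefore $O^K(\eta^2)$, by Lemma \ref{compare} and \eqref{interp}. Near $\{\chi\ne1\}$ we have $h=\id+O^K(\eta^4)$. So the cyclic action on $I$ generated by $\id+\chi\cdot(h-\id)$ is within $O^K(\eta^2)$ of $\sigma$.

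Assume instead that $\eps=|a(\gamma_j)|\ge\eta^4$ for some $j$. Define $\xi$ by \eqref{log}, with $g=\sigma(\gamma_j)$. On the block, the functions $g^l-\id$ with $l\le d$ are at most $\eps$ times a moderate number, by Lemma \ref{compare}. Their $C^R$ norms are at most $K^R$ times a moderate number, by Lemmas \ref{renorm}(c) and \ref{words}(a). By interpolation, $K^{-r}\|\xi\|_r$ is moderate on the block for every $r$.

By Lemma \ref{flow}(a), $|\xi|$ and $|\sigma(\varphi_i)-\id|$ agree up to moderate factors. This has two consequences. First, for bounded $t$ the derivative $(\xi\circ\exp(t\xi))/\xi$ of the flow has moderate values, so that $\exp(t\xi)-\id=O^K(1)$ by Lemma \ref{words}(a). Lemma \ref{flow}(c), with $d$ large, and \eqref{interp} then give $\exp(a(b_l)\xi)=\sigma(b_l)+O^K(\eta^2)$. Second, $\xi=O^K(\eta^4)$ near the points of the support of $\chi$ at which $\chi\ne1$. So the flow on $I$ with generator $a\otimes\chi\xi$ is within $O^K(\eta^2)$ of $\sigma$.
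\end{proof}

\begin{proof}[Proof of Proposition \ref{cone}]
Let $M$ be the height of the family. After passing to a subsequence, either some member is nearly periodic or every sequence of members is aperiodic.

\emph{The aperiodic case.} The points of $\CP_M$ have moderate denominators, so $1/\dist(\tau_s,\CP_M)$ is moderate. Hence the fields $\xi_s$ are moderate. Since $\int_0^1dx/\xi_s=1$, Lemma \ref{elementary}(a) shows that the $1/\xi_s$ are moderate too.

Assume that no $\tau_s$ lies in $\CL_M$. Fix a member $\rho_0$ and let $H_s(x)=\int_0^xdy/\xi_s$. Then
$$H_s\circ\rho_0(e_i)=H_s+\tau_s(e_i)+O^*(\eta).$$
This relation is linear in $(H_s,\tau_s)$. So we may contract these pairs linearly to $(H_0,\tau_0)$, and the corresponding actions stay within $O^*(\eta)$ of $\rho_0$.

Assume instead that $\tau_0\in L_N$ for some member $\rho_0$ and some $N$ of height at most $M$. Then $N$ acts trivially under $\rho_0$. By Lemmas \ref{aperiodic} and \ref{words}(b), elements of $N$ of moderate length act as $\id+O^*(\eta)$ under every $\rho_s$. So $\dist(\tau_s,L_N)=O^*(\eta)$. No $\tau_s$ lies on a second line of $\CL_M$, for it would then be within $O^*(\eta)$ of $\CP_M$. For the members with $\tau_s\notin L_N$ we keep $\xi_s$ and move $\tau_s$ linearly to the nearest point of $L_N$. This deformation is continuous on all of $S$, because the $\xi_s$ are uniformly bounded. It ends in $\CC_N$. The basis in \eqref{cyclic} can be represented by elements of moderate length. The pairs $(H,g)$ are then moderate and within $O^*(\eta)$ of each other, and we contract them linearly. By Lemma \ref{words}(b), the actions stay within $O^*(\eta)$ of $\rho_0$.

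\emph{The nearly periodic case.} Increase $M$, keeping it moderate, so that $p\in\CP_M$. By Lemma \ref{renorm}, the renormalized family is $\CV$-tame and has moderate generators. The primitive vectors of $\CV$ are moderate. It is enough to contract this family, since afterwards the $\nu_s$ can be contracted linearly.

Use the cutoff with $\delta=\eta^{1/2}$. Discard the intervals $I$ on which all $\sigma_0(b_j)$ have displacement less than $\eta^{1/8}$, and set $\chi=0$ on them. Near $\{\chi\ne1\}$ all members are within $O^*(\eta^{1/8})$ of the identity. Hence so are the maps $h$, and the generators are $O^*(\eta^{1/8})$ there by Lemma \ref{elementary}(b) and \eqref{interp}. So Lemma \ref{cut} applies, with $\eps=\eta$. Its first stage changes the actions by $O^*(\eta)$. Its second stage only affects orbits which meet $\{\chi\ne1\}$, and so changes the actions by $O^*(\eta^{1/8})$. For the same reason, the change on the retained intervals is $O^*(\eta^{1/2})$.

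We can now treat each retained interval $I$ separately. From here on $\sigma_s$ denotes the new action on $I+\BZ$, extended by the identity. It has a single direction $a_s$, which we normalize by $|a_s|=1$. Some $\sigma_s(b_j)$ moves a point by at least $\eta^{1/8}/2$. If $a_s$ is not in $\CV$, then $\sigma_s$ is a flow with generator $X_s=a_s\otimes\xi_s$, and $X_s$ is continuous in $s$ by the proof of Lemma \ref{cut}. We have $\|\xi_s\|_0\gtrsim\eta^{1/8}$, so $\xi_s/\|\xi_s\|_0$ is moderate by interpolation. Lemma \ref{elementary}(b) then shows:
\begin{equation}\label{lower}
\text{if }\|\sigma_s(\gamma)-\id\|_0\text{ is small, then }\ \|X_s(\gamma)\|_0\lesssim\|\sigma_s(\gamma)-\id\|_0.
\end{equation}

Choose a new base member $\sigma_0$, with direction in $\CV$ if there is such a member. Apply the rational approximation to $a_0$. Suppose that $|\gamma|=O^K(1)$ and $|a_0(\gamma)|\lesssim1$. Lemma \ref{renorm}(c) bounds the derivatives along the word $\gamma$ before cutting, and by Lemma \ref{words}(b) the bounds survive the cutting. Applying the latter lemma again, we get
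\begin{equation}\label{close}
\sigma_s(\gamma)=\sigma_0(\gamma)+O^K(\eta^{1/2}).
\end{equation}
Note also that a normalized direction in $\CV$ takes no small non-zero values on $\Gamma$.

Assume first that $|a_0(\gamma_j)|\le\eta^{1/4}$ for all $j$. By \eqref{close}, all $\sigma_s(\gamma_j)$ have displacement $O^K(\eta^{1/4})$. For a member with direction in $\CV$, the displacement of $h$ somewhere exceeds $\eta^{1/8}$ divided by a moderate number, and so does that of every non-trivial power of $h$. Hence the direction of such a member is $v$. For the other members, \eqref{lower} and \eqref{project} give $a_s-\Pi(a_s)=O^K(\eta^{1/8})$. We move their generators linearly to $\Pi(a_s)\otimes\xi_s$. This is continuous, for the same reason as the first stage in Lemma \ref{cut}.

All members are now cyclic with direction $v$. Their generating maps $h_s=\sigma_s(\gamma_v)$ are within $O^K(\eta^{1/8})$ of $h_0$, and we contract them linearly to $h_0$. For $|j|\lesssim|v|$ we have $|a_0(j\gamma_v)|\lesssim1$, so the derivatives of $h_0^j$ obey the bounds used for \eqref{close}. By Lemma \ref{words}(b), the actions move by $O^K(\eta^{1/8})$.

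Assume finally that $\eta^{1/4}<|a_0(\gamma)|\le1/K$ for some $\gamma=\gamma_j$. Then $a_0$ is not in $\CV$. By the choice of $\sigma_0$, no $a_s$ is in $\CV$. Put $Y_s=X_s(\gamma)$. The field $Y_0$ is small, and $\|Y_0\|_0\gtrsim\eta^{3/8}$. By \eqref{close} and \eqref{lower}, all the $Y_s$ are small in $C^0$, and hence in $C^1$. For such fields Gronwall's inequality gives
$$\|Y_s-Y_0\|_0\lesssim\|\exp Y_s-\exp Y_0\|_0=O^K(\eta^{1/2}).$$
Write $X_s=\alpha_s\otimes\zeta_s$, where $\zeta_s=Y_s/\|Y_0\|_0$. The $\zeta_s$ are moderate, and by interpolation $\zeta_s=\zeta_0+O^K(\eta^{1/8})$. Choose $y$ with $|\zeta_0(y)|=1$. By Lemma \ref{elementary}(c), $1/\zeta_0$ is moderate between $y$ and $\sigma_0(b_l)(y)$. Therefore
$$\alpha_s(b_l)=\int_y^{\sigma_s(b_l)(y)}\frac{dx}{\zeta_s(x)}=\alpha_0(b_l)+O^K(\eta^{1/8}).$$
We contract the pairs $(\alpha_s,\zeta_s)$ linearly to $(\alpha_0,\zeta_0)$. By Lemma \ref{elementary}(c), the actions move by $O^K(\eta^{1/8})$.

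Doing this on all retained intervals at once gives a contraction. It is $\CV'$-tame, where $\CV'$ is obtained from $\CV$ by adding the directions $v$ that were used. By Lemma \ref{renorm}(b), its reconstruction has complexity $O^K(1)$ and diameter $O^K(\eta^{1/8})$.
\end{proof}

It remains to put the scales together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f:\BS^d\to\CX$ be continuous. Choose a locally finite triangulation of $\BS^d\times(0,1]$ so fine that each simplex $\Delta$ lies in a set
$$\bigl\{(s,t)\ \bigm|\ \eta_\Delta/2<t<2\eta_\Delta,\ \ \|f(s)-f(s_\Delta)\|_{\lceil1/\eta_\Delta\rceil}<\eta_\Delta\bigr\}$$
for some $s_\Delta$ and $\eta_\Delta$. Enumerate the simplices. Then $\eta_\Delta\to0$, so we can use $\Delta$ as the index $n$. The numbers attached to a simplex and to its faces are comparable. The actions $f(s_\Delta)$ are bounded, because the image of $f$ is compact.

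By Proposition \ref{approx}, we can assign to each vertex $\Delta$ a tame action of moderate complexity within $O^*(\eta_\Delta)$ of $f(s_\Delta)$. Suppose that on the boundary of each $j$-simplex $\Delta$ we have a tame family of moderate complexity within $O^*(\eta_\Delta^\kappa)$ of $f(s_\Delta)$, where $\kappa=9^{1-j}$. Proposition \ref{cone}, with $\eta=\eta_\Delta^\kappa$, extends it over $\Delta$, with $\kappa/9$ in place of $\kappa$. There are $d+1$ such steps, and each works for all but finitely many simplices.

We obtain a map $\BS^d\times(0,t_0]\to\CX$, for some $t_0>0$, which extends continuously by $f$ to $\BS^d\times\{0\}$. Its restriction to $\BS^d\times\{t_0\}$ is a tame family. By Theorem \ref{tamecase}, $f$ is null-homotopic. Thus $\CX$ is weakly contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The space $\CX$ is metrizable and covers $\Hom(\BZ^k,G)$. So it is enough to show that if maps $f_m:\BS^d\to\CX$ converge uniformly to a point $\rho$, then for large $m$ they admit null-homotopies which converge uniformly to $\rho$. Put
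$$t_m=\frac1m+\sup_s\|f_m(s)-\rho\|_0^{1/2}.$$
By \eqref{interp}, $\|f_m(s)-\rho\|_r\lesssim t_m$ for every $r$. Triangulate each $\BS^d\times(0,t_m]$ as above, and carry out the preceding construction on all these simplices together. For large $m$ it succeeds on the whole of $\BS^d\times(0,t_m]$. The resulting homotopies converge uniformly to $\rho$. Taking $\eta=t_m$, they end at tame families of moderate complexity within $O^*(\eta^\kappa)$ of $\rho$, where $\kappa=9^{-d}$. One more application of Proposition \ref{cone} contracts these families within $O^*(\eta^{\kappa/9})$ of $\rho$.
\end{proof}

\section{Consequences and remarks}\label{sec-remarks}

In this section we treat nilpotent groups and record a by-product of the approximation by tame actions.

\begin{proof}[Proof of Corollary \ref{nilpotent}]
Every nilpotent subgroup of $G$ is abelian \cite{FF}. So we may assume that $\pi=\BZ^k\times A$ with $A$ finite. The rotation numbers on $A$ are locally constant on $\Hom(\pi,G)$. Fix them, and let $m$ be the order of the group they form. Then $A$ acts through $\BZ/m$. The first formula in \eqref{cyclic} gives a map $H$ which conjugates this finite action to rotations. It depends continuously on the action, and it is the identity if $A$ already acts by rotations. Conjugation by $(1-t)\id+tH$ is therefore a deformation retraction onto $\Hom(\BZ^k,G_m)$, where $G_m$ is the centralizer of the rotation by $1/m$. The group $G_m$ is an $m$-fold cover of $G$. Hence $\CX$ covers $\Hom(\BZ^k,G_m)$, and the preimage of the rotations is the space of translations. The claim follows from the weak contractibility of $\CX$.
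\end{proof}

Rosenberg and Roussarie asked whether there is a structurally stable pair of commuting circle diffeomorphisms with irrational rotation numbers; see \cite[Question 1]{BE}. In class $C^\infty$ there is none:

\begin{kor}
The actions with a finite orbit are dense in $\Hom(\BZ^k,G)$.
\end{kor}

\begin{proof}
By Proposition \ref{approx} it suffices to approximate a tame action by actions for which $\tau$ is rational. If the action is smoothly conjugate to translations, we perturb $\tau$. If it lies in some $\CC_N$, we compose the map $g$ in \eqref{cyclic} with a small translation which makes its translation number rational. In the remaining case $\tau$ is already rational.
\end{proof}

\noindent{\bf Remark:} The exponent in the proof of Theorem \ref{main} deteriorates with the dimension of the sphere. For this reason we obtain a weak homotopy equivalence, and we do not prove that $\SO(2)^k$ is a deformation retract of $\Hom(\BZ^k,G)$. The argument also uses derivatives of all orders, so it says nothing about finite or analytic regularity.

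\begin{thebibliography}{99}

\bibitem{Ben} M. Benhenda, \emph{Circle diffeomorphisms: quasi-reducibility and commuting diffeomorphisms}, Nonlinearity 25 (2012).

\bibitem{Ber} M. Bergeron, \emph{The topology of nilpotent representations in reductive groups and their maximal compact subgroups}, Geom. Topol. 19 (2015).

\bibitem{BE} C. Bonatti and H. Eynard-Bontemps, \emph{Connectedness of the space of smooth actions of $\BZ^n$ on the interval}, Ergodic Theory Dynam. Systems 36 (2016); arXiv:1209.1601.

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007).

\bibitem{Du} J. Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. 1 (1951).

\bibitem{EN} H. Eynard-Bontemps and A. Navas, \emph{The space of $C^{1+ac}$ actions of $\BZ^d$ on a one-dimensional manifold is path-connected}, arXiv:2306.17731.

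\bibitem{FF} B. Farb and J. Franks, \emph{Groups of homeomorphisms of one-manifolds III: nilpotent subgroups}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem{FK} B. Fayad and K. Khanin, \emph{Smooth linearization of commuting circle diffeomorphisms}, Ann. of Math. 170 (2009).

\bibitem{GPS} J. M. G\'omez, A. Pettet and J. Souto, \emph{On the fundamental group of $\Hom(\BZ^k,G)$}, Math. Z. 271 (2012).

\bibitem{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem{Ko} N. Kopell, \emph{Commuting diffeomorphisms}, in Global Analysis, Proc. Sympos. Pure Math. XIV, Amer. Math. Soc., 1970.

\bibitem{Na} A. Navas, \emph{Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$}, Compos. Math. 150 (2014).

\bibitem{Nb} A. Navas, \emph{Groups of circle diffeomorphisms}, University of Chicago Press, 2011.

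\bibitem{Pe} B. Petkovi\'c, \emph{Simultaneous renormalization of commuting circle diffeomorphisms}, arXiv:2610.05049.

\bibitem{PS} A. Pettet and J. Souto, \emph{Commuting tuples in reductive groups and their maximal compact subgroups}, Geom. Topol. 17 (2013), 2513--2593.

\bibitem{Yo1} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984).

\bibitem{Yo2} J.-C. Yoccoz, \emph{Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle}, Ast\'erisque 231 (1995).

\end{thebibliography}

\end{document}
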